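\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{dfn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\def\h{{\mathfrak{h}}}
\def\R{{\bf R}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\gr{{\rm gr}}
\def\la{\langle}
\def\ra{\rangle}
\def\pf{\noindent{\it Proof.} }
\def\qed{\ \rule{3mm}{3mm}\medskip}

\title{Positivity of Schubert calculus on Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the structure constants of ordinary and equivariant Schubert
calculus are nonnegative for every Coxeter group. The proof uses only real
linear algebra. In particular, it explains the nonnegativity for Weyl groups
without flag varieties, and it applies to the Nichols algebra model of every
finite Coxeter group.
\end{abstract}

\section*{Introduction}
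The purpose of this paper is to prove that Schubert calculus is positive for an
arbitrary Coxeter group. We begin with the earlier work on this question. For a
Weyl group, the structure constants count points in intersections of Schubert
varieties in general position \cite{Kl}. Fomin and Kirillov \cite{FK} embedded
the cohomology of the flag variety of type $A$ in a quadratic algebra
${\cal E}_n,$ in the hope of explaining the nonnegativity algebraically. Their
construction was extended to finite Coxeter groups by Kirillov and Maeno
\cite{KM1}, placed inside a Nichols algebra by Bazlov \cite{Ba}, and quantized
in that form in \cite{KM2}. These models depend only on the root system, but
they have not led to a general proof of nonnegativity. The ambient algebras have
recently been shown to be infinite-dimensional already for the symmetric group
on six letters \cite{A+,Zh}.

The ring of Schubert classes makes sense for every Coxeter group \cite{Hi,KK},
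although in general there is no flag variety. For Weyl groups of Kac-Moody
groups, positivity was proved geometrically by Kumar and Nori \cite{KN}, and in
the equivariant form by Graham \cite{Gr}. Watanabe \cite{Wa} gave a
representation-theoretic proof for ordinary Schubert calculus in type $A.$
Dihedral groups can be treated by direct calculation. Berenstein and Richmond
\cite{BR} found a formula for the structure constants of a general reflection
group. It proves positivity for free Coxeter groups, but may have negative
terms in other cases. To our knowledge the general case has remained open, and
no proof avoiding geometry was known for general Weyl groups.

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $m_{sr}$ be the order
of $sr.$ Fix a real matrix $(a_{sr})_{s,r\in S}$ with $a_{ss}=2$ such that, for
$s\neq r,$
\[ \begin{array}{ll}
a_{sr}=a_{rs}=-2\cos(\pi/m_{sr}) & \mbox{if $m_{sr}$ is $2$ or odd,}\\
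a_{sr}<0,\quad a_{sr}a_{rs}=4\cos^2(\pi/m_{sr}) & \mbox{if $m_{sr}\geq 4$ is even,}\\
a_{sr}<0,\quad a_{sr}a_{rs}\geq 4 & \mbox{if $m_{sr}=\infty.$}
\end{array} \]
This includes the geometric representation of any Coxeter group and all
generalized Cartan matrices. The group $W$ acts on $R=\R[\alpha_s\,|\,s\in S]$
by $s\alpha_r=\alpha_r-a_{sr}\alpha_s.$ The equivariant Schubert class
$\xi^u:W\rightarrow R$ is given by Billey's formula \cite{Bi}: if
$y=s_1\cdots s_l$ and $\beta_j=s_1\cdots s_{j-1}\alpha_{s_j},$ then
\begin{equation}\label{billey}
\xi^u(y)=\sum \beta_{j_1}\cdots\beta_{j_k},
\end{equation}
the sum being over the $j_1<\cdots<j_k$ for which $s_{j_1}\cdots s_{j_k}$ is a
reduced word for $u.$ The structure constants are defined by
$\xi^u\xi^v=\sum_w p_{uv}^w\xi^w.$ The polynomial $p_{uv}^w$ is homogeneous of
degree $\ell(u)+\ell(v)-\ell(w),$ and those of degree zero are the structure
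constants of ordinary Schubert calculus. We prove the following. \smallskip\\
{\bf Theorem.} For every Coxeter group $W$ and all $u,v,w\in W,$ the polynomial
$p_{uv}^w$ has nonnegative coefficients in the simple roots $\alpha_s.$
\medskip

We obtain $p_{uv}^w$ as a limit of squared lengths of vectors. In Section 2 we
attach to each $u$ a sheaf $B^u$ on the Bruhat graph, with a bilinear form
whose lowest entry is $\xi^u.$ In Section 3 we prove that the integral of
$B^u\otimes B^v$ along a reduced word of $w$ satisfies Hodge-Riemann
inequalities. The inequality of lowest degree gives the theorem. Both steps
rest on an elementary fact about projectors, Lemma 2, which takes the place of
general position. The proof does not give a cancellation-free combinatorial
rule.

The $B^u$ are sheaves of Braden-MacPherson type \cite{BM} for the reversed
Bruhat order, and we use translation functors in the manner of Fiebig
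\cite{Fi}. The idea of replacing geometry by Hodge-Riemann relations and a
continuity argument comes from McMullen \cite{Mc}, de Cataldo and Migliorini
\cite{CM}, and Elias and Williamson \cite{EW}. Our sign condition on stalks is
modelled on Williamson's local Hodge theory \cite{Wi}. No theorem from these
papers is used below.

\section{Preliminaries}
We grade $R$ by $\deg\alpha_s=1.$ Let $R_+$ be the ideal generated by the
$\alpha_s,$ let $K$ be the fraction field of $R,$ and let $\h$ be the real
vector space with coordinates $\alpha_s.$ We use the following standard facts
\cite{BB,Do,He}. Every root $w\alpha_s$ is positive or negative. The positive
roots $\beta$ are pairwise non-proportional and correspond bijectively to the
reflections $s_\beta.$ The set
\[ N(y)=\{\beta>0\,|\,y^{-1}\beta<0\}=\{\beta>0\,|\,s_\beta y<y\} \]
has $\ell(y)$ elements, and $N(sy)=\{\alpha_s\}\sqcup sN(y)$ if $sy>y.$ Put
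$e_y=\prod_{\beta\in N(y)}\beta.$

An {\it ideal} is a finite lower subset $I$ of $W$ for the Bruhat order. It is
{\it $s$-stable} if $sI=I.$ The set $I\cup sI$ is always an ideal, and the
interval $[1,y]$ is $s$-stable if and only if $sy<y.$

For a function $\phi:W\rightarrow K$ put
\[ (A_s\phi)(y)=\frac{\phi(ys)-\phi(y)}{y\alpha_s}. \]
These operators satisfy $A_s^2=0$ and the braid relations \cite{Hi,KK}. (This
is a statement about dihedral groups, and for even $m_{sr}$ one can make the
matrix symmetric by rescaling a root.) Hence $A_w$ is defined for $w\in W.$
Iterating the identity $\phi(ys)=\phi(y)+(y\alpha_s)(A_s\phi)(y)$ along any
word for $y,$ reduced or not, gives
\[ \phi(y)=\sum_u\xi^u(y)\,(A_u\phi)(1), \]
with $\xi^u(y)$ as in (\ref{billey}). The functionals $(A_u\phi)(1)$ are
triangular with respect to the values of $\phi,$ so (\ref{billey}) does not
depend on the word. We have $\xi^u(u)=e_u,$ and $\xi^u(y)=0$ unless $y\geq u.$
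It follows that
\begin{equation}\label{pformula}
p_{uv}^w=\big(A_w(\xi^u\xi^v)\big)(1).
\end{equation}
Let $Z(I)$ be the ring of functions $\phi:I\rightarrow R$ such that
$\phi(y)\equiv\phi(s_\beta y)\bmod\beta$ for all $y\in I$ and $\beta\in N(y).$

\begin{lem}
{\rm (1)} The functions $\xi^u,$ $u\in I,$ form an $R$-basis of $Z(I).$ In
particular, $Z(I)\rightarrow Z(J)$ is onto for every ideal $J\subset I.$\\
{\rm (2)} Let $I$ be $s$-stable and put $({}^s\phi)(y)=s(\phi(sy)).$ If
$\phi\in Z(I),$ then ${}^s\phi$ and $(\phi-{}^s\phi)/\alpha_s$ belong to $Z(I).$
\end{lem}
\pf (1) For $\beta\in N(y),$ a word for $s_\beta y$ is obtained from a reduced
word for $y$ by deleting the letter with $\beta_j=\beta.$ This does not change
the other $\beta_i$ modulo $\beta,$ so $\xi^u\in Z(I).$ If $y$ is minimal in
the support of $\phi\in Z(I),$ then $e_y$ divides $\phi(y),$ and we can
subtract a multiple of $\xi^y.$

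(2) The assertion on ${}^s\phi$ is clear. The function
$\psi=(\phi-{}^s\phi)/\alpha_s$ has values in $R.$ It satisfies the congruences
for $\beta\neq\alpha_s$ because $\alpha_s$ is prime to $\beta,$ and those for
$\alpha_s$ because ${}^s\psi=\psi.$ \qed

We turn to linear algebra. A {\it filtered space} is a finite-dimensional real
vector space $V$ with an exhaustive filtration
$0=F_{-1}\subset F_0\subset F_1\subset\cdots$ and a symmetric bilinear form
$\la\;,\;\ra.$

\begin{dfn}
A filtered space is polarized if it has an orthogonal decomposition
$V=\bigoplus_kH^k$ such that $F_k=H^0\oplus\cdots\oplus H^k$ and
$h_k=(-1)^k\la\;,\;\ra$ is positive definite on $H^k.$
\end{dfn}
In this case $H^k=F_k\cap F_{k-1}^\perp,$ and we regard $h_k$ as a quadratic
form on $\gr_kV=F_k/F_{k-1}.$ Being polarized is an open condition on the form
and the filtration. A limit of polarized forms is polarized as soon as it is
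nondegenerate on every $F_k.$ Tensor products, orthogonal sums and filtered
orthogonal summands of polarized spaces are polarized.

\begin{lem}
Let $V$ be a filtered space and $P$ a self-adjoint projector with
$PF_k\subset F_{k+1}$ for all $k.$ Give $V_+=PV$ the filtration $PF_k,$ and
$V_-=\ker P$ the filtration $F_k\cap V_-.$ Let $V_q$ be the filtered space $V$
with the form multiplied by $q$ on the orthogonal summand $V_-.$\\
{\rm (1)} If $V_+$ and $V_-$ are polarized, then so is $V_q$ for small $q>0.$\\
{\rm (2)} Suppose that $V$ and one of $V_+,V_-$ are polarized. Then so is the
other, and so is $V_q$ for $0<q\leq1.$ Moreover, every $b\in\gr_kV_+$ is the
image under $P$ of some $b'\in\gr_kV$ with $h_k(b')\leq h_k(b).$
\end{lem}
\pf (1) The map $P+\sqrt q\,(1-P)$ is an isometry from $V_q$ to $V.$ As
$q\rightarrow0,$ the image of $F_k$ converges to $PF_k\oplus(F_k\cap V_-),$
which is the polarized filtration of $V_+\oplus V_-.$

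(2) Let $\dagger$ denote the adjoint for the scalar product $\bigoplus h_k.$ By
the assumptions on $P$ we have $P=D+A-D^\dagger,$ where $DH^k\subset H^{k+1},$
$AH^k\subset H^k$ and $A^\dagger=A.$ The equation $P^2=P$ gives
\[ D^2=0,\qquad AD+DA=D,\qquad A^2-A=DD^\dagger+D^\dagger D. \]
Hence $V$ is the orthogonal sum of the graded $A$-stable subspaces
${\rm Im}\,D^\dagger,$ ${\rm Im}\,D$ and $\ker D\cap\ker D^\dagger.$ On the last
one $P$ preserves the grading, and all the assertions are evident.

Choose an orthonormal basis of ${\rm Im}\,D^\dagger$ consisting of homogeneous
eigenvectors of $A.$ If $v\in H^k$ is one of them and $Av=av,$ then
$D^\dagger Dv=(a^2-a)v\neq0.$ So $a>1$ or $a<0.$ The planes spanned by $v$ and
$Dv$ are graded, $P$-stable and mutually orthogonal, and their sum is
${\rm Im}\,D^\dagger\oplus{\rm Im}\,D.$ We may therefore assume that $V$ is one
such plane. Then $V_+$ is spanned by $Pv$ in filtration degree $k,$ and $V_-$ by
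$(1-P)v$ in filtration degree $k+1.$ We have
\[ \la Pv,Pv\ra=(-1)^ka,\qquad\la(1-P)v,(1-P)v\ra=(-1)^{k+1}(a-1). \]
Thus each of $V_+,V_-$ is polarized if and only if $a>1.$ In that case
$h_k(Pv)=a>h_k(v).$ Finally, $V_q$ has signature $(1,1),$ and in $V_q$ we have
$(-1)^k\la v,v\ra=a-q(a-1)>0$ for $0<q\leq1.$ \qed

A {\it free module} will mean a graded free $R$-module of finite rank. Let $M$
be a free module with a basis in nonnegative degrees. Its fibre $M(x)$ at a
point $x\in\h$ is filtered by the images $F_k$ of $\bigoplus_{j\leq k}M_j,$ and
$\gr\,M(x)=M/R_+M.$ A homomorphism of degree $d$ maps $F_k$ into $F_{k+d},$ and
a surjection of degree zero maps $F_k$ onto $F_k.$ A homogeneous homomorphism
is split injective if and only if it induces an injection on $\gr.$ We write
${}^sM$ for $M$ with the action of $R$ twisted by $s.$ A bilinear form on $M$
gives the form $s\la\;,\;\ra$ on ${}^sM,$ and $({}^sM)(x)=M(sx).$ If $M$ has a
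nondegenerate form, $M^\vee\subset K\otimes M$ denotes the dual lattice.

\begin{dfn}
A sheaf $\F$ of weight $c$ on an ideal $I$ consists of free modules $\F_y,$
$y\in I,$ called stalks, and a graded submodule
$\Gamma(\F)\subset\bigoplus_y\F_y$ of sections. Each stalk carries a
nondegenerate symmetric $R$-valued bilinear form with
$\deg\la a,b\ra=\deg a+\deg b+c.$ For families $f,g$ we write $\la f,g\ra$ for
the function $y\mapsto\la f_y,g_y\ra.$ We require:\\
{\rm (S1)} $\Gamma(\F)\rightarrow\F_y$ is onto for every $y;$\\
{\rm (S2)} $\Gamma(\F)=\{g\in\bigoplus_yK\otimes\F_y\;|\;\la g,f\ra\in Z(I)
\mbox{ for all }f\in\Gamma(\F)\};$\\
{\rm (S3)} the costalk $\F_y^!:=e_y\F_y^\vee$ is contained in $\F_y.$
\end{dfn}
A {\it morphism} is a family of $R$-linear maps between stalks, all of the same
degree, which sends sections to sections. It need not respect the forms. An
{\it isomorphism} is required to have degree zero and to be an isometry. The
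image of a self-adjoint idempotent endomorphism is again a sheaf.

\begin{lem}
Let $\F$ and $\G$ be sheaves on $I,$ and let $J\subset I$ be an ideal.\\
{\rm (1)} If $f\in\Gamma(\F),$ $f_y=0,$ $\beta\in N(y)$ and $z=s_\beta y,$ then
$f_z\in\beta\F_z.$\\
{\rm (2)} The stalks over $J$ and the restrictions of sections form a sheaf
$\F|_J.$\\
{\rm (3)} If a section vanishes at all $z<y,$ its value at $y$ lies in
$\F_y^!.$ Every element of $\F_y^!$ is the value of a section which vanishes at
all $z\not\geq y.$\\
{\rm (4)} The adjoint of a morphism is a morphism. Every morphism
$\F|_J\rightarrow\G|_J$ extends to a morphism $\F\rightarrow\G.$
\end{lem}
\pf (1) By (S1) and (S2), $f_z\in\beta\F_z^\vee.$ Hence $e_zf_z\in\beta\F_z$ by
(S3), and $\beta$ does not divide $e_z.$

(2) We may assume $J=I\setminus\{y\}.$ Let $g$ be a family on $J$ whose
pairings with all sections lie in $Z(J).$ Then $g_z\in\F_z^\vee$ for $z\in J.$
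For $f\in\Gamma(\F),$ the function $\la g,f\ra$ extends to an element of
$Z(I),$ whose value at $y$ is well defined in $R/e_yR.$ If $f_y=0,$ this value
is zero by (1). We obtain a homomorphism $\F_y\rightarrow R/e_yR.$ Since $\F_y$
is free, it is given by pairing with some $g_y\in\F_y^\vee.$ The extended
family is a section by (S2).

(3) The first assertion follows from (S1) and (S2). For the second, restrict to
the ideal $\{z\in I\,|\,z\not\geq y\}\cup\{y\}.$ There a family supported at
$y$ with value in $\F_y^!$ is a section by (S2).

(4) The adjoint is defined over $K.$ It preserves sections by (S2), and hence
stalks by (S1). To extend a morphism $\varphi,$ assume again
$J=I\setminus\{y\}.$ Choose homogeneous sections $f^i$ whose values at $y$ form
a basis of $\F_y.$ Extend $\varphi(f^i|_J)$ to homogeneous sections $g^i$ of
$\G,$ and put $\varphi(f^i_y)=g^i_y.$ It remains to see that $\varphi f$ is a
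section when $f_y=0.$ This follows from (1) and from (S2) for $\G.$ \qed

Let $\F$ be a sheaf of weight $c$ on an $s$-stable ideal $I,$ and write
$\alpha=\alpha_s.$ Give $\F_y\oplus{}^s\F_{sy}$ the $K$-valued form
\[ \la(a,b),(a',b')\ra=\big(\la a,a'\ra-s\la b,b'\ra\big)/\alpha, \]
and put $\pi(a,b)=a$ and $\iota(a)=(\alpha a,0).$ For $f\in\Gamma(\F)$ put
$\tilde f_y=(f_y,f_{sy}).$ We define
\[ \Gamma(\theta_s\F)=\{\tilde f+\iota g\;|\;f,g\in\Gamma(\F)\}, \]
and let $(\theta_s\F)_y$ be its image in $\F_y\oplus{}^s\F_{sy}.$ It is an
$R$-module, because
$p\tilde f=\widetilde{(sp)f}+\iota\big(\frac{p-sp}{\alpha}f\big)$ for $p\in R.$
The construction commutes with restriction to $s$-stable ideals.

\begin{lem}
$\theta_s\F$ is a sheaf of weight $c-1.$ The maps $\pi:\theta_s\F\rightarrow\F$
and $\iota:\F\rightarrow\theta_s\F$ are adjoint morphisms of degrees $0$ and
$1,$ $\pi\iota=\alpha,$ and $\pi$ is onto on sections. If $y<y'=sy,$ then
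exchanging the two components gives an isometry
$(\theta_s\F)_{y'}\cong{}^s(\theta_s\F)_y,$ and there is an exact sequence
\begin{equation}\label{seq}
0\longrightarrow\F_y\stackrel{\iota}{\longrightarrow}(\theta_s\F)_y
\longrightarrow{}^s\F_{y'}\longrightarrow0.
\end{equation}
\end{lem}
\pf The sequence is exact by Lemma 3(1). The section
$\widetilde{\alpha g}-\iota g$ has the value $(0,\alpha g_{sz})$ at $z,$ and
this gives the assertion on $y'.$ Hence the stalks are free. The assertions on
$\pi$ and $\iota$ are immediate, so only (S2) and (S3) need proof.

We have $\la\tilde f,\tilde g\ra=(\phi-{}^s\phi)/\alpha$ for $\phi=\la f,g\ra.$
By Lemma 1, pairings of sections lie in $Z(I).$ Conversely, let $\gamma$ be a
family whose pairings with all sections lie in $Z(I).$ Pairing with the
$\iota g$ shows that $\pi\gamma\in\Gamma(\F).$ After subtracting
$\widetilde{\pi\gamma}$ we can write $\gamma_z=(0,\alpha g_{sz}),$ with
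$g_z\in K\otimes\F_z.$ Then $\la\gamma,\tilde f\ra={}^s\la g,f\ra,$ so
$g\in\Gamma(\F)$ and $\gamma=\widetilde{\alpha g}-\iota g.$ This proves (S2).

Put $V=(\theta_s\F)_y$ and let $v\in e_yV^\vee.$ Then $\pi v\in\F_y^!.$ Take
$f\in\Gamma(\F)$ with $f_y=\pi v$ which vanishes at all $z\not\geq y.$ The
section $\tilde f$ vanishes at all $z<y,$ so $\tilde f_y\in V\cap e_yV^\vee.$
After subtracting it we have $v=(0,b).$ Since $e_{y'}=\alpha\,s(e_y),$ the
condition $v\in e_yV^\vee$ gives $b\in\F_{y'}^!.$ By Lemma 3(3) there is a
section $g$ with $g_y=0$ and $g_{y'}=b,$ so $v=\tilde g_y\in V.$ This proves
(S3) at $y,$ and (S3) at $y'$ follows by applying $s.$ \qed

\section{Hodge sheaves}
\begin{dfn}
A sheaf $\F$ of weight $c$ is a Hodge sheaf if, for every $y,$\\
{\rm (H1)} $\F_y$ has a basis in degrees $d$ with $0\leq d\leq(\ell(y)-c)/2;$\\
{\rm (H2)} $\F_y(x)$ is polarized for every $x\in\h$ such that $\beta(x)>0$ for
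all $\beta\in N(y).$\\
It is strict at $y$ if the upper bound in {\rm (H1)} is not attained. For
$u\in I,$ a Schubert sheaf $B^u$ on $I$ is a Hodge sheaf of weight $\ell(u)$
which is strict at every $y\neq u,$ and has $B^u_u=R$ with $\la1,1\ra=e_u.$
\end{dfn}
Note that $B^u_y=0$ if $y\neq u$ and $\ell(y)\leq\ell(u).$ The module $Z(I),$
with stalks $R$ and forms $\la1,1\ra=1,$ is a Schubert sheaf $B^1.$ For
$d\geq0,$ let $\F\la d\ra$ be $\F$ with all degrees raised by $d$ and the forms
multiplied by $(-1)^d.$ If $\F$ is a Hodge sheaf of weight $c,$ then
$\F\la d\ra$ is a Hodge sheaf of weight $c-2d.$

If $\F_y$ has a basis in degrees $d_i,$ then $\F_y^!$ has a basis in degrees
$\ell(y)-c-d_i.$ Together with Lemma 3(3), this gives the following.
\smallskip\\
$(*)$ If $\F$ is strict at a maximal element $y$ of $I,$ then an endomorphism
of $\F$ of degree zero which vanishes on $I\setminus\{y\}$ is zero.

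\begin{lem}
Suppose that Schubert sheaves $B^u$ on $I$ are given for all $u\in I.$ Then
every Hodge sheaf $\G$ of weight $c$ on $I$ is isomorphic to an orthogonal sum
of sheaves $B^u\la d\ra$ with $\ell(u)=c+2d.$
\end{lem}
\pf We use induction on $|I|.$ Let $y\in I$ have maximal length, and put
$J=I\setminus\{y\}.$ There is a sum $\G'$ of sheaves $B^u\la d\ra$ with
$u\neq y,$ and an isomorphism $\G'|_J\cong\G|_J.$ Extend it to a morphism
$\varphi:\G'\rightarrow\G.$ Since $\G'$ is strict at $y,$ $(*)$ gives
$\varphi^*\varphi=1.$ Hence $\G$ is the orthogonal sum of $\G'$ and a Hodge
sheaf supported at $y.$

The stalk $M$ of the latter satisfies $M=e_yM^\vee$ by Lemma 3(3). By (H1), $M$
has a basis in the single degree $d=(\ell(y)-c)/2.$ Its Gram matrix is $e_y$
times a real matrix, and $(-1)^d$ times this matrix is positive definite by
(H2). So this summand is a sum of copies of $B^y\la d\ra.$ \qed

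The sheaf $B^u\la d\ra$ is not strict at $u.$ Therefore, once Schubert sheaves
exist on $I$ for all $u\in I,$ they are unique up to isomorphism. Likewise, the
restriction of $B^u$ to a smaller ideal is a Schubert sheaf if that ideal
contains $u,$ and is zero otherwise.

\begin{prop}
For every ideal $I$ and every $u\in I,$ there is a Schubert sheaf $B^u$ on $I.$
If $I$ is $s$-stable and $su<u,$ then $\theta_sB^u$ is a Hodge sheaf.
\end{prop}
\pf We use induction on $|I|,$ the case $I=\{1\}$ being trivial. Let $y'$ be
maximal in $I,$ and put $I'=I\setminus\{y'\}.$

Suppose first that $I\neq[1,y'].$ The sheaves $B^u$ on $I'$ and on $[1,y']$
(taken to be zero on an ideal not containing $u$) are isomorphic on the
intersection. Glue them, a section being a family whose two restrictions are
sections. By Lemma 3(2) this is a Schubert sheaf. If $I$ is $s$-stable, it is a
union of smaller $s$-stable intervals $[1,z],$ so the second assertion also
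follows by induction.

Now let $I=[1,y'].$ Choose any $s$ with $y:=sy'<y',$ and put $\alpha=\alpha_s$
and $J=I\setminus\{y,y'\}.$ The ideal $J$ is $s$-stable. We shall construct all
the $B^u,$ and show that $\theta_sB^u$ is a Hodge sheaf, strict at $y',$
whenever $su<u.$ By uniqueness this proves the proposition for every $s.$

For $u=y',$ the sheaf $B^u$ is supported at $y'.$ The stalks of $\theta_sB^u$
at $y$ and $y'$ are $R,$ with the forms $e_y$ and $s(e_y),$ so the assertions
hold. In Steps 1--4 we assume $u\neq y'$ and $su<u.$ Then $u\in J.$ Let $\F$ be
the sheaf $B^u$ on $I',$ and put $c=\ell(u)$ and $n=\ell(y)-c.$ Call $x\in\h$
{\it admissible} if $\alpha(x)<0$ and $\beta(x)>0$ for all $\beta\in N(y).$
This means that $sx$ is positive on $N(y'),$ so admissible points exist.
\smallskip

{\it Step 1. Extension of $\theta_s(\F|_J)$ to $y.$}
By induction and Lemma 5, $\theta_s(\F|_J)$ is the restriction of a Hodge sheaf
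$\G'$ of weight $c-1$ on $I'$ which is strict at $y.$ Extend $\pi$ to a
morphism $\pi':\G'\rightarrow\F,$ and let $\iota'$ be its adjoint. Since
$\alpha-\pi'\iota'$ vanishes on $J,$ it maps $\F_y$ into $\F_y^!.$ Hence
\begin{equation}\label{defect}
\alpha\la a,b\ra-\la\iota'a,\iota'b\ra=e_y\,\nu(a,b),\qquad a,b\in\F_y,
\end{equation}
for a symmetric $R$-valued bilinear form $\nu.$ Put $m=(n-1)/2.$ Then
$\deg\nu(a,b)=\deg a+\deg b-2m,$ while $\F_y$ has a basis in degrees $\leq m.$
So $\nu$ is induced by a form with real Gram matrix on the quotient $M$ of
$\F_y$ by the basis vectors of degree $<m.$

Suppose $M\neq0.$ Then $m$ is an integer, and $\G'_y$ has a basis in degrees
$\leq m.$ Evaluate at an admissible $x,$ and let $0\neq a\in H^m(\F_y(x)).$ The
vector $\iota'a$ is orthogonal to $F_{m-1},$ because $\pi'$ preserves the
filtrations. It therefore lies in $H^m(\G'_y(x)),$ and
$(-1)^m\la\iota'a,\iota'a\ra\geq0.$ Since $\alpha(x)<0,$ equation
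(\ref{defect}) gives $(-1)^{m+1}\nu(a,a)>0.$ Thus $M,$ with its basis placed in
degree $m+1$ and with the form $e_y\nu,$ is the stalk of a sum of copies of
$B^y\la m+1\ra.$

Let $\G$ be the orthogonal sum of $\G'$ and these copies (none if $M=0$). It is
a Hodge sheaf of weight $c-1$ on $I'.$ Let $\iota:\F\rightarrow\G$ have as
components $\iota'$ and the projection $\F_y\rightarrow M,$ and let $\pi$ be
its adjoint. These morphisms extend the given ones on $J,$ and
$\pi\iota=\alpha$ by (\ref{defect}). Put $V=\G_y.$
\smallskip

{\it Step 2. The map $\iota:\F_y\rightarrow V$ is split injective.}
Evaluate at an admissible $x,$ and let $0\neq a\in H^k(\F_y(x)).$ As before,
$\iota a$ is orthogonal to $F_{k-1}.$ If $\iota a\in F_k,$ then
$\iota a\in H^k(V(x)),$ and
\[ 0\leq(-1)^k\la\iota a,\iota a\ra=\alpha(x)\,(-1)^k\la a,a\ra<0. \]
This is absurd, so $\iota$ is injective on $\gr.$ By transposition,
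$\pi:\G_y^!\rightarrow\F_y^!$ is onto.
\smallskip

{\it Step 3. The stalk at $y'.$}
Let $C=V/\iota\F_y,$ a free module, and let $\bar v$ denote the class of
$v\in V.$ Put $P=1-\iota\pi/\alpha$ and
\begin{equation}\label{Cform}
\la\bar v,\bar v'\ra=\la\pi v,\pi v'\ra-\alpha\la v,v'\ra=-\alpha\la Pv,Pv'\ra.
\end{equation}
This is a nondegenerate form on $C.$ We define $\F_{y'}={}^sC.$

If $v\in K\otimes V$ represents an element of $\alpha e_yC^\vee,$ then
$Pv\in e_yV^\vee\subset V,$ and $Pv$ represents the same element. This is (S3)
at $y'.$ Since $\F_y\rightarrow M$ is onto, $C$ is a quotient of $\G'_y.$ So
its basis lies in nonnegative degrees $<(n+1)/2=(\ell(y')-c)/2.$ This is (H1),
with strict inequality.

For (H2), let $x$ be admissible, and apply Lemma 2(2) to $V(x)$ and $P.$ By
Step 2, $V_-=\iota\F_y(x)$ is $\F_y(x)$ with its filtration shifted by one and
its form multiplied by $\alpha(x)<0.$ So $V_-$ is polarized, and therefore
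$V_+$ is polarized. By (\ref{Cform}), $C(x)=\F_{y'}(sx)$ is polarized.
\smallskip

{\it Step 4. The sections.}
Let $\Sigma$ be the graded group of those $\gamma\in\Gamma(\G)$ which are equal
to $\widetilde{\pi\gamma}$ on $J.$ We claim that
\begin{equation}\label{sigma}
\pi\Sigma=\Gamma(\F),\qquad\Gamma(\G)=\Sigma+\iota\Gamma(\F).
\end{equation}
Given $f\in\Gamma(\F),$ extend $\widetilde{f|_J}$ to $\gamma\in\Gamma(\G).$
Then $\pi\gamma-f$ is supported at $y,$ and by Step 2 we can make it zero by
changing $\gamma_y$ by an element of $\G_y^!.$ Given $\gamma\in\Gamma(\G),$
write $\gamma|_J=\tilde f+\iota g$ and extend $g$ to $I'.$ Then
$\gamma-\iota g\in\Sigma.$ This proves (\ref{sigma}).

For $\gamma\in\Sigma,$ extend $\pi\gamma$ to $I$ by giving it the value
$\bar\gamma_y\in\F_{y'}$ at $y'.$ Let $\phi$ be the pairing of two such
extended families, coming from $\gamma$ and $\gamma',$ and let
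$\psi=\la\gamma,\gamma'\ra.$ Both $\phi|_{I'}$ and $\psi$ belong to $Z(I'),$ and
\[ s(\phi(sz))=\phi(z)-\alpha\psi(z)\qquad\mbox{for all }z\in J\cup\{y\}. \]
For $z\in J$ this is the definition of the form on $\theta_s\F,$ and for $z=y$
it is (\ref{Cform}). Taking $z=y$ gives $\phi(y')\equiv\phi(y)\bmod\alpha.$
Comparing $z=y$ with $z=s_\beta y$ for $\beta\in N(y)$ gives
$\phi(y')\equiv\phi(s_{s\beta}y')\bmod s\beta.$ Hence $\phi\in Z(I).$

Define the sections on $I$ to be the $R$-span of these extended families and of
the families supported at $y'$ with value in $\F_{y'}^!.$ Their pairings lie in
$Z(I).$ By (\ref{sigma}) they map onto $\Gamma(\F)$ and onto $\F_{y'}.$ A
family which pairs with all of them into $Z(I)$ is, after subtracting a
section, supported at $y',$ and its value then lies in $\F_{y'}^!.$ So (S2)
holds, and we have constructed $B^u$ on $I.$

By (\ref{sigma}) and (\ref{Cform}), $v\mapsto(\pi v,\bar v)$ is an isometric map
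from $V$ to $(\theta_sB^u)_y.$ It is bijective by (\ref{seq}). The stalk of
$\theta_sB^u$ at $y'$ is then ${}^sV.$ Since $sN(y)\subset N(y'),$ it follows
that $\theta_sB^u$ is a Hodge sheaf, strict at $y'.$
\smallskip

{\it Step 5. The case $su>u.$}
The sheaf $\G=\theta_sB^{su}$ has already been constructed on $I.$ It is a
Hodge sheaf of weight $\ell(u),$ it is strict at $y',$ and $\G_u\neq0$ by
(\ref{seq}). Decompose $\G|_{I'}$ by Lemma 5. All the summands are indexed by
elements of length $\geq\ell(u),$ so one of them is $B^u.$ Extend the
orthogonal projection onto this summand to an endomorphism $\varepsilon$ of
$\G.$ By $(*)$ we have $\varepsilon^2=\varepsilon=\varepsilon^*.$ The image of
$\varepsilon$ is the required sheaf on $I.$ \qed

\begin{lem}
If $b^u$ is a section of $B^u$ of degree zero with $b^u_u=1,$ then
$\la b^u,b^u\ra=\xi^u$ on $I.$
\end{lem}
\pf The difference is an element of $Z(I)$ of degree $\ell(u)$ which vanishes
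at every $y$ with $\ell(y)\leq\ell(u).$ At a minimal point $y$ of its support,
its value would be divisible by $e_y,$ whose degree is larger than $\ell(u).$
\qed

\noindent
{\bf Example.} Let $W$ be of type $A_3,$ $u=s=s_2,$ $y=s_1s_3s_2$ and
$\vartheta=\alpha_1+\alpha_2+\alpha_3.$ In Step 1 we have $\F_y=R$ with the
form $\vartheta,$ and
$\G=B^1\oplus B^{s_1s_2}\la1\ra\oplus B^{s_3s_2}\la1\ra.$ The form on $V$ is
diagonal with entries $1,-\alpha_1\vartheta,-\alpha_3\vartheta,$ and
$\iota(1)=(\vartheta,1,1)$ has square $\alpha_2\vartheta.$ Hence the stalk of
$B^{s_2}$ at $s_2s_1s_3s_2$ has a basis in degrees $0$ and $1.$ This is the
local intersection cohomology of the corresponding Schubert divisor along its
singular locus.

\section{Main result}
Fix a reduced word $w=s_1\cdots s_l,$ and put $I_j=[1,s_1\cdots s_j].$ Then
$I_j=I_{j-1}\cup I_{j-1}s_j.$ Fix also a point $x\in\h$ with $\alpha_s(x)>0$ for
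all $s.$ A tensor product of sheaves need not be a sheaf in our sense, so we
use a weaker notion.

\begin{dfn}
A presheaf $\F$ on an ideal consists of free modules $\F_y$ with bases in
nonnegative degrees, a graded submodule $\Gamma(\F)\subset\bigoplus_y\F_y$
which satisfies {\rm (S1)} and the conclusion of Lemma {\rm 3(1)}, and a real
symmetric bilinear form $Q_y$ on each $\F_y(x).$ It is polarized if all the
$\F_y(x)$ are polarized.
\end{dfn}
Given (S1), the conclusion of Lemma 3(1) says that for $\beta\in N(y)$ and
$z=s_\beta y$ there is an $R$-linear map $\rho:\F_y\rightarrow\F_z/\beta\F_z$
with $\rho(f_y)\equiv f_z$ for all sections $f.$ These maps can be tensored.
Hence the stalkwise tensor product of two presheaves, with sections spanned by
the $f\otimes g,$ is a presheaf. By (H2), $B^u\otimes B^v$ is a polarized
presheaf on $I_l.$

Let $\F$ be a presheaf on $I_j,$ let $t$ be a real number, and put
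$\eta_j(y)=-y\alpha_{s_j}.$ We define $T_j^t\F$ on $I_{j-1}$ as follows. Its
sections are the families
\[ y\mapsto(f_y,f_{ys_j}),\qquad f\in\Gamma(\F)+\eta_j\Gamma(\F). \]
Its stalk at $y$ is the module of their values in $\F_y\oplus\F_{ys_j}.$ The
form on the fibre at $x$ is
\begin{equation}\label{Tform}
\bigoplus_{z\in\{y,ys_j\}}\frac{\exp(t\,\eta_j(z)(x))}{\eta_j(z)(x)}\;Q_z .
\end{equation}
Only the forms depend on $t.$ For $t=0,$ the weights in (\ref{Tform}) are the
coefficients of the operator $A_{s_j}.$

\begin{lem}
$T_j^t\F$ is a presheaf. Suppose that $\F$ is polarized. Then $T_j^t\F$ is
polarized for all large $t,$ and if it is polarized for one value of $t,$ it is
polarized for all larger values.
\end{lem}
\pf Write $s=s_j,$ $\{y,ys\}=\{y_-<y_+\}$ and $\beta=y_-\alpha_s>0.$ Then
$\eta_j(y_\pm)=\pm\beta.$ Since $\eta_j\in Z(I_j),$ the elements of
$\Gamma(\F)+\eta_j\Gamma(\F)$ are compatible with the maps $\rho.$ The stalk at
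$y$ is therefore
\[ M_y=\{(a_+,a_-)\in\F_{y_+}\oplus\F_{y_-}\;|\;\rho(a_+)\equiv a_-\bmod\beta\}, \]
all the pairs $(0,\beta a)$ being values of multiples of $\eta_j-\beta.$ It is
free, because of the exact sequence
\begin{equation}\label{seqT}
0\longrightarrow\F_{y_-}\stackrel{\beta}{\longrightarrow}M_y
\longrightarrow\F_{y_+}\longrightarrow0.
\end{equation}
Suppose that $(f_y,f_{ys})=0,$ and let $\beta'\in N(y)$ and $z=s_{\beta'}y.$ If
$z=ys,$ then $(f_z,f_{zs})=0.$ Otherwise $\beta'\in N(ys),$ so
$(f_z,f_{zs})\in\beta'(\F_z\oplus\F_{zs}).$ The quotient of
$\F_z\oplus\F_{zs}$ by $M_z$ is free over $R/(z\alpha_s),$ and
$\beta'\neq\pm z\alpha_s.$ Hence $(f_z,f_{zs})\in\beta'M_z,$ and $T^t_j\F$ is a
presheaf.

We have $M_y(x)=\F_{y_+}(x)\oplus\F_{y_-}(x).$ Let $P$ be the projection onto
the first summand. Since $\beta P$ is an endomorphism of $M_y$ of degree one,
$PF_k\subset F_{k+1}.$ By (\ref{seqT}) and (\ref{Tform}), both spaces $V_\pm$
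of Lemma 2 are polarized. Up to a positive factor, increasing $t$ by $t'$
multiplies the form on $V_-$ by $\exp(-2t'\beta(x)).$ Now apply Lemma 2. \qed

For $\delta>0$ put $t_j=\delta^j$ and $\Pi_j=T_{j+1}^{t_{j+1}}\cdots
T_l^{t_l},$ with $\Pi_l$ the identity. Thus $\Pi_j$ takes presheaves on $I_l$
to presheaves on $I_j.$

\begin{lem}
If $\delta$ is small enough, then $\Pi_j(B^1\otimes B^1)$ is polarized for all
$j.$
\end{lem}
\pf Fix $j$ and $y\in I_j.$ The fibre at $x$ of the stalk at $y$ is the algebra
of real functions of $(\epsilon_{j+1},\ldots,\epsilon_l)\in\{0,1\}^{l-j}.$ Put
$y_j=y$ and $y_i=y_{i-1}s_i^{\epsilon_i}.$ Consider the functions
\[ \lambda_i=(y_{i-1}\alpha_{s_i})(x),\qquad
\omega_i=\eta_i(y_i)(x)=(2\epsilon_i-1)\lambda_i,\qquad j<i\leq l. \]
The function $\lambda_i$ vanishes nowhere and depends only on the $\epsilon_k$
with $k<i.$ So the squarefree monomials in the $\omega_i$ form a basis. Those
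of degree $\leq k$ lie in $F_k,$ and they span it, since (\ref{seqT}) gives
$\dim\gr_k=\binom{l-j}{k}.$ The form is
\[ (a,b)\mapsto\sum_\epsilon\frac{\exp(\sum_it_i\omega_i)\,ab}{\prod_i\omega_i}. \]
Summing over $\epsilon_l,\epsilon_{l-1},\ldots$ in turn, we see that this is
$2^{l-j}$ times the coefficient of $\prod_i\omega_i$ in
$\exp(\sum t_i\omega_i)\,ab.$

If $\lambda$ is a linear form and $s_i\lambda=\lambda-\kappa\alpha_{s_i},$ then
\[ y_i\lambda=\tfrac12\,y_{i-1}(\lambda+s_i\lambda)-\tfrac12\,\kappa\,\eta_i(y_i). \]
By induction, $\lambda_i$ is an affine-linear combination of the $\omega_k$
with $k<i.$ Put $\zeta_i=t_i\omega_i.$ The algebra is defined by the relations
$\zeta_i^2=(t_i\lambda_i)^2,$ where $t_i\lambda_i$ is affine-linear in the
$\zeta_k,$ $k<i,$ with coefficients in $\delta\R[\delta].$ Its structure
constants in the basis of squarefree monomials in the $\zeta_i$ are therefore
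polynomials in $\delta.$ At $\delta=0$ they are those of
$\R[\zeta_{j+1},\ldots,\zeta_l]/(\zeta_i^2).$

Up to a positive factor, our form is the coefficient of $\prod\zeta_i$ in
$\exp(\sum\zeta_i)\,ab.$ At $\delta=0$ it is a tensor power of the polarized
plane with $\la1,1\ra=\la1,\zeta\ra=1$ and $\la\zeta,\zeta\ra=0.$ Since being
polarized is an open condition, the lemma follows. \qed

\begin{prop}
Let $\delta$ be as in Lemma $8.$ Then $\Pi_j(B^u\otimes B^v)$ is polarized for
all $j$ and all $u,v\in I_l.$
\end{prop}
\pf We use descending induction on $j,$ the case $j=l$ being known. Assume the
assertion for $j.$ Fix $y\in I_{j-1},$ and for a Hodge sheaf $\F$ on $I_l$ put
\[ U_t(\F,v)=\big(T_j^t\Pi_j(\F\otimes B^v)\big)_y(x),\qquad
U_t^{u,v}=U_t(B^u,v). \]
The underlying spaces and their filtrations do not depend on $t.$ By Lemmas 7
and 8, all the $U_t^{u,v}$ are polarized for large $t,$ and $U_t^{1,1}$ is
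polarized for every $t\geq t_j.$ Let $t^*$ be the smallest number $\geq t_j$
such that all the $U_t^{u,v}$ are polarized for all $t>t^*.$ It suffices to
show that they are polarized at $t^*.$ Indeed, there are finitely many pairs
$(u,v),$ so openness then forces $t^*=t_j.$

Fix norms on the spaces $\gr_kU^{u,v}.$ We claim that for all $k,u,v$ there is
a constant $\kappa>0$ such that the form $h_k$ of $U_t^{u,v}$ satisfies
\begin{equation}\label{bound}
h_k(b)\geq\kappa\|b\|^2\qquad\mbox{for }t^*<t\leq t^*+1.
\end{equation}
We prove this by induction on $2k+\ell(u)+\ell(v).$ For $k<0$ there is nothing
to prove, and for $u=v=1$ it holds by compactness. By symmetry we may assume
$u\neq1.$ Choose $s$ with $su<u,$ and put $\alpha=\alpha_s(x)>0.$

Form $\theta_sB^u$ on the ideal $I_l\cup sI_l,$ and let $\G$ be its restriction
to $I_l.$ By Proposition 1 and Lemma 5,
\[ \G\cong\bigoplus_iB^{u_i}\la d_i\ra,\qquad u_i\in I_l,\quad
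\ell(u_i)=\ell(u)-1+2d_i. \]
Hence $V=U_t(\G,v)$ is polarized for $t>t^*,$ and $\gr_kV$ is the orthogonal
sum of the spaces $\gr_{k-d_i}U_t^{u_i,v}.$ Since
\[ 2(k-d_i)+\ell(u_i)=2k+\ell(u)-1, \]
the induction hypothesis gives a bound (\ref{bound}) for $\gr_kV.$

The morphisms of Lemma 4 induce maps $\pi:V\rightarrow U_t^{u,v}$ and
$\iota:U_t^{u,v}\rightarrow V$ which do not depend on $t.$ They are adjoint for
every $t,$ and they satisfy $\pi\iota=\alpha$ and $\iota F_k\subset F_{k+1}.$
Surjectivity on sections is preserved by tensor products and by the $T_i,$ so
$\pi$ maps $F_k$ onto $F_k.$ Consider the projector $P=\iota\pi/\alpha.$ The
map $\pi$ identifies the filtered space $V_+$ with $U_t^{u,v},$ the form of the
latter being divided by $\alpha.$ So $V_+$ is polarized for $t>t^*.$ By Lemma
2(2), every $b\in\gr_kU_t^{u,v}$ is the image of some $b'\in\gr_kV$ with
\[ h_k(b)\geq\alpha\,h_k(b'). \]
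Since $\|b\|$ is at most a fixed multiple of $\|b'\|,$ the bound for $V$
implies (\ref{bound}).

In a fixed basis adapted to the filtration, the determinant of the form of
$U_t^{u,v}$ on $F_k$ is $\pm\prod_{i\leq k}\det h_i.$ By (\ref{bound}) it stays
away from zero as $t$ decreases to $t^*.$ So the limit form is nondegenerate on
every $F_k,$ and $U_{t^*}^{u,v}$ is polarized. \qed

\begin{thm}
For all $u,v,w\in W,$ we have $p_{uv}^w\in\R_{\geq0}[\alpha_s\,|\,s\in S].$
\end{thm}
\pf We may assume $u,v\leq w,$ since otherwise $p_{uv}^w=0.$ The section
$b^u\otimes b^v$ of degree zero gives a vector in $F_0$ of the space
$\Pi_0(B^u\otimes B^v)_1(x).$ For small $\delta$ its square is nonnegative by
Proposition 2. By Lemma 6 and (\ref{Tform}), this means that
\[ \sum_{\epsilon\in\{0,1\}^l}\xi^u(y_l)\,\xi^v(y_l)
\prod_{i=1}^l\frac{\exp(\delta^i\eta_i(y_i))}{\eta_i(y_i)}\;\geq\;0
\quad\mbox{at }x, \]
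where $y_i=s_1^{\epsilon_1}\cdots s_i^{\epsilon_i}.$ As $\delta\rightarrow0,$
the sum tends to $(A_w(\xi^u\xi^v))(1).$ By (\ref{pformula}) we obtain
$p_{uv}^w(x)\geq0.$ In particular, the structure constants of degree zero are
nonnegative for every Coxeter system and every matrix $(a_{sr})$ as in the
Introduction.

Now let $p_{uv}^w$ have degree $d>0,$ and take any
$\sigma_1,\ldots,\sigma_d\in S.$ Enlarge $S$ by new generators
$r_1,\ldots,r_d,$ with $a_{r_i\sigma_i}=a_{\sigma_ir_i}=-1$ and all other new
off-diagonal entries equal to zero. Let $z$ belong to the abelian group
generated by the $r_i.$ For $y\in W,$ formula (\ref{billey}) gives
$\xi^u(zy)=z(\xi^u(y)),$ and likewise for $v.$ Hence
$(A_w(\xi^u\xi^v))(z)=z(p_{uv}^w).$ The reflection $r_i$ sends
$\alpha_{\sigma_i}$ to $\alpha_{\sigma_i}+\alpha_{r_i},$ and fixes the other
simple roots except $\alpha_{r_i}.$ Therefore, in the larger group,
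\[ p_{uv}^{r_1\cdots r_dw}=\Big(\prod_{i=1}^d\frac{r_i-1}{\alpha_{r_i}}\Big)p_{uv}^w
=\frac{\partial^d\,p_{uv}^w}{\partial\alpha_{\sigma_1}\cdots\partial\alpha_{\sigma_d}}. \]
The left side is a structure constant of degree zero, so it is nonnegative. The
right side is a positive multiple of the coefficient of
$\alpha_{\sigma_1}\cdots\alpha_{\sigma_d}$ in $p_{uv}^w.$ \qed

Suppose now that $W$ is finite and acts by its geometric representation. Let
$\partial_s=(1-s)/\alpha_s$ be the divided difference operators on $R.$ The
Schubert classes $X_u$ of the coinvariant algebra are the homogeneous elements
of degree $\ell(u)$ with $\partial_wX_u=\delta_{uw}$ whenever
$\ell(w)=\ell(u).$ Bazlov \cite{Ba} constructed an embedding $\mu$ of the
coinvariant algebra into the Nichols algebra ${\cal B}(V_W)$ associated with
the reflections of $W.$

\begin{cor}
For every finite Coxeter group, including $H_3$ and $H_4,$ the product $X_uX_v$
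is a nonnegative linear combination of the $X_w.$ Hence the convex cone spanned
by the elements $\mu(X_w)$ in ${\cal B}(V_W)$ is closed under multiplication.
\end{cor}
\pf For homogeneous $f\in R$ put $\hat f(y)=(-1)^{\deg f}y(f).$ Then
$\hat f\in Z(W),$ the map $f\mapsto\hat f$ is multiplicative, and
$A_s\hat f=\widehat{\partial_sf}.$ Represent $X_u$ by a homogeneous polynomial.
Expanding $\hat X_u$ in the Schubert basis gives
$\hat X_u\equiv\xi^u\bmod R_+Z(W).$ Hence $\partial_w(X_uX_v)=p_{uv}^w$ when
$\ell(w)=\ell(u)+\ell(v).$ \qed

\noindent
{\bf Remark.} The order of the real field is essential in Theorem 1. For
$m_{sr}>3$ one has $p_{s,rs}^{srs}=a_{sr}a_{rs}-1.$ If $m_{sr}=5,$ this number
is $(1+\sqrt5)/2,$ and its Galois conjugate is negative. In the proof, the
order enters through the signs of the roots. We evaluate at $\alpha_s<0$ to
construct the sheaves in Proposition 1, and at $\alpha_s>0$ to compare their
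integrals in Proposition 2.

\end{document}
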